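\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{assum}[theo]{Assumption}
\newtheorem{rema}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\s}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\e}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\bt}{\bar\theta}
\newcommand{\hl}{\hat\lambda}
\newcommand{\UU}{\mathsf U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Large deviations for isothermal elastodynamics]{The Jensen--Varadhan Rate for a System of Conservation Laws: Large Deviations of an Anharmonic Chain with Shocks}
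\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A hyperbolic conservation law has many weak solutions, and a noisy microscopic model gives a probability to each of them. For a scalar law, Jensen and Varadhan identified the exponential cost of a weak solution as the positive part of its entropy production. We consider this question for a system, the $p$-system obtained from an anharmonic chain of order $N$ particles with conservative noise of strength $\s$.

For $\log N\ll\s\ll N$, we prove that the probability of following a given BV weak solution, of any amplitude, decays at speed $N$ with exactly the Jensen--Varadhan rate. For small BV data and any $1\ll\s\ll N$, we also prove a Gaussian bound at speed $N$ on all deviations from the entropy solution, oscillating ones included. The proofs compare the law of the chain, in a weighted relative entropy, with local Gibbs states built from viscous fronts.
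\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Systems of conservation laws describe many particle models at large scales. A basic example is a chain of masses joined by anharmonic springs and held at a fixed temperature. Its stretch and velocity are governed by the $p$-system, that is, the isothermal Euler equations in Lagrangian coordinates. This paper is about the rare fluctuations of such a chain in the presence of shocks.

The entropy condition discards the weak solutions that contain expansive shocks. A noisy model does not forbid these solutions. It makes them exponentially unlikely, and the exponent measures how much the entropy condition is violated.

For the asymmetric exclusion process, which has one conserved quantity, this exponent was found by Jensen \cite{Jen} and Varadhan \cite{Var}. It is the total entropy created by the expansive shocks. To our knowledge, the exponent has not been determined for any microscopic model whose limit is a genuinely coupled nonlinear system. For systems there is no comparison principle, and the published limit theorems with shocks give only subsequential convergence to a set of weak solutions \cite{FT,Fri,MO1,MO2}.

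We prove two results for the chain. Theorem~\ref{thm rate} determines the exponent at every path of bounded variation, with no smallness assumption. Theorem~\ref{thm conc} shows that, for small BV data, every macroscopic deviation from the entropy solution is exponentially unlikely, however irregular it is. Our starting point is the method used by Meng and Vasseur \cite{MV} for the Navier--Stokes equations: the jumps of a BV solution are replaced by viscous waves in disjoint transition zones, and the distance to the resulting profile is measured by a weighted relative entropy. We carry this method over to probability laws on the configurations of the chain.

\section{Precise statement of the results}
The state of site $x$ is $\om_x=(r_x,p_x)\in\R^2$, the stretch of a spring and the momentum of a particle. The spring potential is $V$, the temperature is $1$, and $b_x=(V'(r_x),p_x)$. For $\theta=(\theta^r,\theta^p)\in\R^2$, the one-site Gibbs measure is the probability measure
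\[
\nu_\theta(d\om)=\exp\bigl(\theta\cdot\om-V(r)-p^2/2-G(\theta)\bigr)\,d\om .
\]
Its mean is $\UU(\theta)=G'(\theta)=(R(\theta^r),\theta^p)$. The tension is $\tau=R^{-1}$. For $U=(r,p)$ we write $\theta(U)=(\tau(r),p)$.

\begin{assum}\label{ass}
The potential $V$ is smooth, $0<c_1\le V''\le c_2$, and $\tau''>0$.
\end{assum}
These conditions are also imposed in \cite{MO2}, where an example is given. They hold throughout the paper. The macroscopic system is
\begin{equation}\label{psystem}
r_t=p_y,\quad p_t=\tau(r)_y,\qquad\text{that is,}\qquad U_t=J\theta(U)_y,\quad J=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation}
Its entropy is the free energy $\eta$, the Legendre transform of $G$, with flux $q=-p\tau(r)$. We write $\eta(U|U')=\eta(U)-\eta(U')-\theta(U')\cdot(U-U')$.

Fix $T,\Lambda>0$ and a state $U_*$, and let $\Omega=(-\Lambda,\Lambda)$, $\theta_*=\theta(U_*)$ and $n=\lfloor\Lambda N\rfloor$. For a sequence $u_x=(u^r_x,u^p_x)$, set $\nabla u_x=u_{x+1}-u_x$ and
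\[
(\cL u)_x=\s(u_{x+1}-2u_x+u_{x-1})+\bigl(u^p_x-u^p_{x-1},\,u^r_{x+1}-u^r_x\bigr).
\]
The chain evolves by
\begin{equation}\label{sde}
d\om_x=(\cL b)_x\,dt+\sqrt{2\s}\,(dB_x-dB_{x-1}),\qquad |x|\le n,
\end{equation}
where the $B_x$ are independent planar Brownian motions. For $|x|>n$ we set $b_x=\theta_*$ and $\om_x=U_*$. This is Newton's law with the conservative noise of \cite{Fri,MO1,MO2}, and with a reservoir at each end. The product $\pi$ of the measures $\nu_{\theta_*}$ is invariant. We always assume that
\[
\s=\s_N\to\infty,\qquad \e:=\s/N\to0 .
\]

Let $U^0\in BV(\Omega)$. Let $P_0$ be the product of the $\nu_{\theta^0_x}$, where $\theta^0_x$ is the average of $\theta(U^0)$ over $[x/N,(x+1)/N]$ and $U^0=U_*$ outside $\Omega$. We denote by $P$ the law of \eqref{sde} started from $P_0$. Block averages and the empirical profile are defined by
\begin{gather*}
\ell=\lceil\s^{3/4}\rceil,\qquad \varphi_j=\ell^{-2}(\ell-|j-\ell|)_+,\qquad \hat u_x=\sum_j\varphi_ju_{x-j},\\
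U^N(t,y)=\hat\om_{\lfloor Ny\rfloor}(Nt).
\end{gather*}
Note that $\hat u_x$ only involves sites strictly to the left of $x$.

Let $U$ be a bounded weak solution of \eqref{psystem} on $\Omega_T=(0,T)\times\Omega$, with weak initial trace $U(0)$. Its Jensen--Varadhan rate is
\begin{equation}\label{rate}
I(U)=\int_\Omega\eta(U(0)|U^0)\,dy+\sup_{\phi\in C_c^\infty(\Omega_T),\ 0\le\phi\le1}\bigl\langle\eta(U)_t+q(U)_y,\phi\bigr\rangle .
\end{equation}
We set $I(U)=\infty$ if $U$ is not a weak solution. For a BV weak solution, the chain rule shows that the supremum equals $\int_{J_U}\mathsf p^+\,dt$. Here $J_U$ is the jump set, and a jump from $U_-$ to $U_+$ with speed $c$ produces entropy at the rate
\[
\mathsf p=-c[\eta]+[q]=c\Bigl([r]\,\frac{\tau(r_-)+\tau(r_+)}2-\int_{r_-}^{r_+}\tau\Bigr).
\]

Our first result identifies $I$ as the cost of a path.

\begin{theo}\label{thm rate}
For $U\in L^\infty(\Omega_T)$, let $A_\rho$ be the event $\{\|U^N-U\|_{L^2(\Omega_T)}<\rho\}$.
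\begin{enumerate}
\item For every such $U$,
\[
\lim_{\rho\to0}\limsup_{N\to\infty}\frac1N\log P(A_\rho)\le-I(U).
\]
\item Assume that $\s/\log N\to\infty$, that $U\in L^\infty(0,T;BV(\Omega))$, and that $U(t)=U_*$ outside a fixed compact subset of $\Omega$. Then for every $\rho>0$,
\[
\liminf_{N\to\infty}\frac1N\log P(A_\rho)\ge-I(U).
\]
\end{enumerate}
\end{theo}

Our second result controls all deviations at once. Let $\mathcal S_t$ be the semigroup of small BV entropy solutions of \eqref{psystem} on the line \cite{Bre}.

\begin{theo}\label{thm conc}
There exist $\de_0,\hl,c_*>0$, depending only on $V$ and $U_*$, with the following property. Assume that $U^0=U_*$ outside $[-\Lambda_0,\Lambda_0]$, that $\mathrm{TV}(U^0)\le\de_0$, and that $\Lambda\ge\Lambda_0+4\hl T$. Then for all $t\in[0,T]$ and $\rho>0$,
\[
\limsup_{N\to\infty}\frac1N\log P\bigl(\|U^N(t)-\mathcal S_tU^0\|_{L^1(\Omega)}\ge\rho\bigr)\le-\frac{c_*\rho^2}{\Lambda}.
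\]
The same bound holds when the norm is replaced by its average over $[0,T]$.
\end{theo}

\begin{rema}
Theorem~\ref{thm rate} is a local principle in the strong topology. We do not prove exponential tightness in that topology, nor the lower bound outside BV, so we do not claim a full large deviation principle. The case of bounded $\s$ is not treated.
\end{rema}

\section{Large deviations and stability with shocks}
We first recall the scalar theory. Jensen \cite{Jen} and Varadhan \cite{Var} proved the upper bound for the totally asymmetric exclusion process, and the lower bound for special paths. Quastel and Tsai \cite{QT} obtained the full principle, using the exact solvability of that model. Viscous scalar laws with small noise were studied by Bellettini, Bertini, Mariani and Novaga \cite{BBMN} and by Mariani \cite{Mar}. Their lower bound concerns weak solutions whose positive and negative entropy productions can be separated. Conti and De Lellis \cite{CD} and Poliakovsky \cite{Pol1,Pol2} constructed recovery sequences at BV limits for related deterministic functionals, and Section~\ref{sec recovery} follows their method.

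For systems, Yau's relative entropy method \cite{Yau} gives the hydrodynamic limit while the solution is smooth; see \cite{EO} for the chain. After shocks form, Fritz and T\'oth \cite{FT}, Fritz \cite{Fri}, and Marchesani and Olla \cite{MO1,MO2} use compensated compactness, with $\s\gg\sqrt N$. For the chain, the limits are only known to be in $L^2$, and their uniqueness is stated as an open problem in \cite{MO2}. The uniqueness theorem of \cite{CKV} and the trace theorem of \cite{Tal} both require bounded solutions.

\subsection{$a$-contraction and viscous front tracking}
A shock is stable in relative entropy only after it is shifted and the entropy is weighted. Kang and Vasseur \cite{KV} proved such a contraction for weak Navier--Stokes shocks under large perturbations. We use their nonlinear Poincar\'e inequality and the scheme of their proof. Chen, Krupa and Vasseur \cite{CKV} combined shifts and weights with front tracking, and Chen, Kang and Vasseur \cite{CKaV} introduced front tracking with viscous waves. Chen, Faile and Krupa \cite{CFK} observed that a quadratic bound on the shifts controls the $L^1$ distance to the semigroup, and we conclude in the same way.

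From \cite{MV} we take the organization of the viscous algorithm. It consists of disjoint transition zones, a decreasing sequence of interaction distances, a placement of outgoing waves that makes the weight decrease, and a total variation weighted by the order of generation. The cutoff in the order of generation is due to Baiti and Jenssen \cite{BJ}.

\subsection{With noise}
The relative entropy of two laws is a single number, so it is not clear where to put a weight. We expand it by the chain rule, from left to right, and weight the conditional entropies. This builds on the use of entropies of marginals in \cite{Var,Fri}. The shifts must depend on the random configuration. We update them at the rings of a Poisson clock and condition on the outcomes, which costs only $o(N)$ in entropy.

\section{Uniform bounds}
In this section, $C$ depends only on $V$. We write $H(\cdot|\cdot)$ for the relative entropy of measures. The Cram\'er--Rao and Brascamp--Lieb inequalities give $1/c_2\le R'\le1/c_1$. By the Bakry--\'Emery criterion, the $\nu_\theta$ satisfy a logarithmic Sobolev inequality and a Poincar\'e inequality, uniformly in $\theta$ \cite{BGL}. The entropy inequality then gives, for any law $\varrho$ on $\R^2$ with mean $\bar\om$,
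\begin{equation}\label{gibbs1}
|\bar\om-\UU(\theta)|^2\le CH(\varrho|\nu_\theta),\qquad \int|\om-\UU(\theta)|^2d\varrho\le C+CH(\varrho|\nu_\theta).
\end{equation}
The explicit form of $\nu_\theta$ gives
\begin{equation}\label{gibbs2}
H(\varrho|\nu_{\theta'})-H(\varrho|\nu_\theta)=-(\theta'-\theta)\cdot(\bar\om-\UU(\theta))+O(|\theta'-\theta|^2).
\end{equation}

\subsection{The weighted entropy}
We call a law $Q$ of $(\om(0),B)$ on $[0,NT]$ \emph{tame} if it has a bounded density with respect to the stationary law. By the Girsanov--F\"ollmer theorem \cite{Fol}, under $Q$ equation \eqref{sde} holds with an additional adapted drift $-(h_x-h_{x-1})\,dt$, and
\begin{equation}\label{girsanov}
H(Q|P)=H(Q_0|P_0)+\int_0^{NT}\cC\,dt,\qquad \cC=\frac1{4\s}\sum_x\E|h_x|^2 .
\end{equation}
Let $\mu_t$ be the law of $\om(t)$ under a tame $Q$. We also allow $Q$ to be conditioned on an event of positive probability that is determined before the times under consideration. In that case $\E$ and $\cC$ refer to the conditioned law.

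Fix a sequence $\bt_x$, equal to $\theta_*$ for $|x|>n$, and let $\nu$ be the product of the $\nu_{\bt_x}$. Let $\cF_x$ be generated by $\om_i$, $i\le x$. Let $H_x$ be the relative entropy of $\mu_t$ with respect to $\nu$ on $\cF_x$, and let $\mu_{x}(\cdot)$ be the conditional law of $\om_x$ given $\cF_{x-1}$. For weights $a_x\ge0$, define
\[
e_x=H_x-H_{x-1}=\E\,H(\mu_x(\cdot)|\nu_{\bt_x})\ge0,\qquad \cH=\sum_xa_xe_x .
\]
With $\partial_i$ the gradient in $\om_i$, set $\xi_i=\partial_i\log(d\mu_t/d\nu)$, and $\xi_i=0$ for $|i|>n$. Finally, let
\[
\xi_i^x=\E[\xi_i|\cF_x],\qquad D_i=\E|\nabla\xi_i|^2,\qquad \cD=\s\sum_iD_i .
\]
For $|i|\le n$ and Lipschitz $\phi$, integration by parts gives
\begin{equation}\label{ibp}
\E[\phi\,(b_i-\bt_i)]=\E[\phi\,\xi_i]+\E[\partial_i\phi].
\end{equation}

\begin{lemm}\label{lem entropy}
Each $e_x$ is absolutely continuous in time. For almost every $t$ and every $\kappa\in(0,1]$,
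\begin{equation}\label{entropy}
\begin{aligned}
\frac{d\cH}{dt}\le{}&-(1-\kappa)(\min a)\,\cD+\frac{\max a}{\kappa}\,\cC+\sqrt{\mathcal X}\,\bigl(\sqrt\cD+2\sqrt\cC\bigr)\\
&-\sum_x\nabla a_x\,\E[\xi_x^{x,p}\xi_{x+1}^{x,r}]+\sum_xa_x\,\E\xi_x\cdot(\cL\bt)_x ,
\end{aligned}
\end{equation}
where $a_{n+1}=a_n$ and $\mathcal X=\s\sum_x|\nabla a_x|^2\,\E|\xi_x^x|^2$.
\end{lemm}

\begin{proof}
Put $j_i=\s\nabla\xi_i-h_i$. By It\^o's formula and \eqref{ibp}, the forward equation reads
\[
\frac d{dt}\E\phi=\sum_i\E\Bigl[\partial_i\phi\cdot\Bigl(j_i-j_{i-1}+(\xi^p_i-\xi^p_{i-1},\xi^r_{i+1}-\xi^r_i)+(\cL\bt)_i\Bigr)\Bigr].
\]
We take for $\phi$ the logarithm of the density of $\mu_t$ with respect to $\nu$ on $\cF_x$. Then $\partial_i\phi=\xi_i^x$ for $i\le x$, and summation by parts gives
\begin{equation}\label{marginal}
\frac{dH_x}{dt}=-\sum_{i<x}\E[\nabla\xi_i^x\cdot j_i]+\E[\xi_x^x\cdot j_x]+\E[\xi_x^{x,p}\xi_{x+1}^{x,r}]+\sum_{i\le x}\E\xi_i\cdot(\cL\bt)_i .
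\end{equation}
This holds for $-n-1\le x\le n+1$, with $\cF_{n+1}=\cF_n$.

To justify this choice of $\phi$, let $f=d\mu_t/d\pi$. It is bounded, and it solves a uniformly parabolic equation with a source in $L^2_tH^{-1}(\pi)$, so $f\in L^2_tH^1(\pi)$. We may therefore test with $\log(f_x+\vartheta)$, where $f_x$ is the marginal density and $\vartheta>0$. The case $x=n$ shows that the Fisher information of $f$ is integrable in time. We then let $\vartheta\to0$ by dominated convergence. Passing from $\pi$ to $\nu$ only adds an affine test function.

We now form $\sum_xa_x(H_x-H_{x-1})$. By Abel summation and the Cauchy--Schwarz inequality, the last three terms of \eqref{marginal} give the last three terms of \eqref{entropy}. For the first one, fix $i$. Let $\Delta_{i+1}=\E[\,\cdot\,|\cF_{i+1}]$ and $\Delta_x=\E[\,\cdot\,|\cF_x]-\E[\,\cdot\,|\cF_{x-1}]$ for $x>i+1$. These are mutually orthogonal projections. The contribution of $i$ is
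\[
-\sum_{x>i}a_x\E[\Delta_x\nabla\xi_i\cdot\Delta_xj_i]\le\sum_{x>i}a_x\Bigl(-(1-\kappa)\s\,\E|\Delta_x\nabla\xi_i|^2+\frac{\E|\Delta_xh_i|^2}{4\kappa\s}\Bigr).
\]
Since $\sum_x\E|\Delta_x\nabla\xi_i|^2=D_i$ and $\sum_x\E|\Delta_xh_i|^2\le\E|h_i|^2$, the lemma follows.
\end{proof}

\subsection{Local equilibrium}
Let $W_x=(w_x,z_x)$ be the block average of $b-\bt$. It is $\cF_{x-1}$-measurable. We set
\begin{gather*}
k_x=\E\,H(\mu_x(\cdot)|\nu_{\bt_x+W_x}),\qquad m_x=\E[\om_x|\cF_{x-1}]-\UU(\bt_x+W_x),\\
\mathsf r_x=\ell^{-1}+\ell\sum_{|i-x|\le2\ell}D_i,\qquad
\eta_{\theta}(W)=H(\nu_{\theta+W}|\nu_\theta)=\frac{z^2}2+\int_0^wtR'(\theta^r+t)\,dt .
\end{gather*}
The function $\eta_\theta(W)$ is comparable to $|W|^2$.

\begin{lemm}\label{lem local}
For any law of finite relative entropy,
\begin{gather}
e_x=k_x+\E\,\eta_{\bt_x}(W_x)+\E[W_x\cdot m_x],\qquad \E|m_x|^2\le Ck_x,\label{loc1}\\
\sum_x\E\bigl|\hat\om_x-\widehat{\UU(\bt)}_x\bigr|^2\le C\sum_x(\ell^{-1}+e_x).\label{loc2}
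\end{gather}
If its Fisher information is finite, then
\begin{gather}
\E|\nabla W_x|^2\le\sum_j\varphi_jD_{x-j}+C\ell^{-3},\label{loc3}\\
\E|\xi^x_x-W_x|^2+\E|\xi^x_{x+1}-W_x|^2+k_x\le C\mathsf r_x .\label{loc4}
\end{gather}
If moreover $\bt\equiv\theta_*$, then $\sum_x\E|\hat\om_x-\UU(\theta_*+W_x)|^2\le C\sum_x\mathsf r_x$.
\end{lemm}

\begin{proof}
The identity in \eqref{loc1} follows by inserting $\nu_{\bt_x+W_x}$ in the logarithm that defines $e_x$. The bound on $m_x$ is \eqref{gibbs1}. The variables $\om_x-\E[\om_x|\cF_{x-1}]$ are orthogonal. By \eqref{gibbs1}, their variances are at most $C(1+\min(e_x,k_x))$. This and \eqref{gibbs1} prove \eqref{loc2}.

For deterministic scalars $\gamma_i$, apply \eqref{ibp} to the components of $\sum\gamma_i(b_i-\bt_i)$. Young's inequality gives
\begin{equation}\label{avg}
\E\Bigl|\sum\gamma_i(b_i-\bt_i)\Bigr|^2\le\E\Bigl|\sum\gamma_i\xi_i\Bigr|^2+C\sum\gamma_i^2 .
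\end{equation}
Together with Jensen's inequality, this proves \eqref{loc3}.

Let $\check W=\sum_j\varphi_j(b-\bt)_{x+j}$ and $\check\xi=\sum_j\varphi_j\xi_{x+j}$. By \eqref{ibp}, they have the same conditional expectation given $\cF_x$. Hence, for $i=x$ and $i=x+1$,
\[
\xi_i^x-W_x=\E\bigl[(\xi_i-\check\xi)+(\check W-W_x)\,\big|\,\cF_x\bigr].
\]
Both differences have second moment at most $C\mathsf r_x$, the second one by \eqref{avg}. The logarithmic gradient of $d\mu_x(\cdot)/d\nu_{\bt_x+W_x}$ is $\xi_x^x-W_x$, so the logarithmic Sobolev inequality bounds $k_x$. This proves \eqref{loc4}.

For the last statement, the proof of \eqref{loc2} compares $\hat\om$ with the block average of $\UU(\theta_*+W)$, with $k_x$ in place of $e_x$. We then remove this block average using \eqref{loc3}.
\end{proof}

\section{Main idea of the proof}
Both theorems are deduced from statements about laws $Q=Q_N$ whose relative entropy with respect to $P$ is of order $N$. Propositions~\ref{prop stab} and~\ref{prop upper} may be applied along subsequences.

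\begin{prop}\label{prop stab}
Under the assumptions of Theorem~\ref{thm conc}, let $Q$ be tame with $\limsup N^{-1}H(Q|P)\le\mathsf k$. Then, with $C$ depending only on $V$ and $U_*$,
\[
\limsup_{N\to\infty}\ \sup_{t\le T}\ \E_Q\|U^N(t)-\mathcal S_tU^0\|_{L^1(\Omega)}\le C\sqrt{\Lambda\mathsf k}.
\]
\end{prop}

\begin{prop}\label{prop upper}
Let $U\in L^\infty(\Omega_T)$. Let $Q$ be tame with $\limsup N^{-1}H(Q|P)\le\mathsf k<\infty$ and $\E_Q\|U^N-U\|^2_{L^2(\Omega_T)}\to0$. Then $I(U)\le\mathsf k$.
\end{prop}

\begin{prop}\label{prop lower}
Under the assumptions of Theorem~\ref{thm rate}(2), let $U$ be a weak solution and let $\rho>0$. There are path laws $Q$ with $Q(A_\rho)\to1$ and $\limsup N^{-1}H(Q|P)\le I(U)+\rho$.
\end{prop}

\subsection{Proof of Theorem \ref{thm rate} and Theorem \ref{thm conc}}
Let $A$ be an event with $P(A)>0$. Condition $P$ on $A\cap\{|\om(0)|\le K\}$, with $K$ so large that this event has probability at least $P(A)/2$. The resulting law $Q$ is tame, $Q(A)=1$, and $H(Q|P)\le\log2-\log P(A)$.

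Applied to the events in Theorem~\ref{thm conc}, Proposition~\ref{prop stab} gives $\rho\le C\sqrt{\Lambda\mathsf k}$ whenever $-N^{-1}\log P(A)\to\mathsf k$ along a subsequence. This proves that theorem. For Theorem~\ref{thm rate}(1), we take $A=A_{\rho_N}$ along a diagonal sequence with $\rho_N\to0$ and apply Proposition~\ref{prop upper}. For part (2), we combine Proposition~\ref{prop lower}, for an arbitrary $\rho'\le\rho$, with the entropy inequality
\[
Q(A_{\rho'})\log P(A_{\rho'})\ge-H(Q|P)-\log2 .
\]

\subsection{Outline of the proofs of the propositions}
Sections~\ref{sec construction} to~\ref{sec shifts} prove Proposition~\ref{prop stab}. There $\bt$ is a front tracking approximation whose fronts are smoothed over about $\s$ sites. By Lemma~\ref{lem local}, the right side of \eqref{entropy} becomes the expectation of a deterministic functional of $W$ in each transition zone. A suitable speed for each front makes this functional smaller than the dissipation.

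Proposition~\ref{prop upper} is proved in Section~\ref{sec upper} by using the test function in \eqref{rate} as the weight.

Proposition~\ref{prop lower} is proved in Section~\ref{sec lower}. We insert viscous profiles along the admissible jumps of $U$, and reversed profiles along the others. We then force the law of the chain to be exactly the corresponding local Gibbs state. Beyond the macroscopic cost, this costs only $O(N\log N/\s)$.

\section{Construction of the approximate solution}\label{sec construction}
\subsection{Viscous profiles}
Let $U_-\ne U_+$ satisfy the Rankine--Hugoniot relation $-c[U]=J[\theta]$, so that $c_1\le c^2\le c_2$. Write $\theta=\theta_-+(w,z)$ and define
\[
\Gamma(w)=c\bigl(R(\theta^r_-+w)-R(\theta_-^r)\bigr)-\frac wc,\qquad \cP(\theta)=\frac c2\Bigl(z+\frac wc\Bigr)^2+\int_0^w\Gamma .
\]
Then $\cP'(\theta)=c(\UU(\theta)-U_-)+J(\theta-\theta_-)$, and the Rankine--Hugoniot relation gives $\cP(\theta_+)-\cP(\theta_-)=\mathsf p$. The traveling waves of $U_t=J\theta_\zeta+\theta_{\zeta\zeta}$ with these data are the solutions of $\bt'=-\cP'(\bt)$.

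\begin{lemm}\label{lem profile}
The gradient flow of $\cP$ has an orbit that joins the two points $\theta_\pm$, from the higher value of $\cP$ to the lower one, with exponential convergence at both ends.

Suppose that $c>0$, that $\theta_\pm$ are near $\theta_*$, and that $s=-[\theta^r]>0$. Write the orbit as $\bt^r=\theta^r_--s\alpha$ and let $k=-R''(\theta_-^r)>0$. Then $0<\alpha<1$ and
\begin{equation}\label{profile}
\alpha'=(1+O(s))\frac{cks}{2(1+c^{-2})}\,\alpha(1-\alpha),\qquad \frac{d\bt}{d\alpha}=-s\bigl((1,-1/c)+O(s)\bigr).
\end{equation}
\end{lemm}

\begin{proof}
Changing the signs of $\cP$ and $z$ if necessary, we assume $c>0$. The function $\Gamma$ is strictly concave, with simple zeros at $0$ and $[\theta^r]$. So $\cP$ has exactly two critical points, a nondegenerate minimum and a nondegenerate saddle. The component of the strict sublevel set of the saddle value that contains the minimum is bounded. One branch of the unstable manifold of the saddle enters it, and therefore converges to the minimum.

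In the second case $\theta_-$ is the saddle. On $[-s,0]$ we have $\Gamma'=O(s)$ and $\Gamma(-s\alpha)=(1+O(s))\frac{ck}2s^2\alpha(1-\alpha)$. The equation gives $z'=c(w'+\Gamma)$ and $w''+(c+1/c+\Gamma')w'+c\Gamma=0$. Thus $g=-w'/\Gamma(w)$ satisfies
\[
g'=c-(c+1/c)g+\Gamma'(w)(g^2-g).
\]
An interval $|g-c^2/(1+c^2)|\le Cs$ is forward invariant. Linearization at the saddle shows that $g(-\infty)$ lies in its interior. Both estimates in \eqref{profile} follow.
\end{proof}

\subsection{Fronts and interactions}
We fix $\de\in(0,1)$ and an integer $k_0$ with $2^{-k_0}\le\de$. Parametrize the Lax curves $T_i(s)$, $i=1,2$, so that $|s|=|[\theta^r]|$, with $s>0$ for rarefactions. A non-physical front is an arbitrary jump. It has family $3$ and strength $|s|=|[\theta]|$. Two fronts \emph{approach} if the left one has the larger family, or if they have the same physical family and one of them is a shock.

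Approximate $U^0$ within $\de$ in $L^1$ by a step function, without increasing its total variation or enlarging $[-\Lambda_0,\Lambda_0]$. Solve the Riemann problems and cut the rarefactions into fronts of strength at most $\de$. Each front receives a label and the order $0$. When adjacent approaching fronts with strengths $s,s'$, orders $k,k'$ and outer states $U_\pm$ interact, we proceed as follows.
\begin{enumerate}
\item If their families are $2$ and $1$, we solve the Riemann problem. Each outgoing wave is one front, with the label and order of the incoming front of its family.
\item If both have family $i$ and $\max(k,k')<k_0$, we solve the Riemann problem. The $i$-wave is one front, with the label and order of an incoming front of least order. The other wave is new and has order $\max(k,k')+1$. If it is a rarefaction, we cut it into fronts of strength at most $\de$.
\item If both have family $i$ and $\max(k,k')=k_0$, the outgoing $i$-front joins $U_-$ to $T_i(s+s')U_-$ and is labeled as in (2). A new non-physical front of order $k_0+1$ joins this state to $U_+$.
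\item If a non-physical front meets an $i$-front of strength $s$, the latter now joins $U_-$ to $T_i(s)U_-$, and the former joins this state to $U_+$. Labels and orders are kept.
\end{enumerate}
Fronts of zero strength are removed. By \cite[Lemma 7.2]{Bre}, in each family the total outgoing strength differs from the total incoming strength by at most $C|ss'|$. Define
\[
\mathsf V=\sum_\beta2^{k_\beta}|s_\beta|,\qquad \mathsf Q=\sum_{\beta,\beta'\text{ approaching}}2^{k_\beta+k_{\beta'}}|s_\beta s_{\beta'}| .
\]

\begin{lemm}\label{lem ft}
If $\de_0$ is small, the following holds for every sequence of interactions. We have $\mathsf V+\mathsf Q\le C\de_0$, and each interaction decreases $\mathsf Q$ by at least $|ss'|/2$. Each rarefaction front has strength at most $2\de$. The non-physical fronts have total strength at most $\de$. The numbers of fronts and of interactions are bounded by an integer $M$ that does not depend on the sequence.
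\end{lemm}

The proof is in Appendix~\ref{app}. In particular, only finitely many lists of fronts can occur. We denote by $C_\de$ and $c_\de$ positive constants that may depend on this finite collection, but not on $N$ or $Q$.

\subsection{Transition zones and the weight}
Each front $\beta$ has a position $x_\beta$, a profile $\bt_\beta(\zeta)$, and a nondecreasing function $\alpha_\beta(\zeta)$ that goes from $0$ to $1$. Both functions are smooth and are constant on each side of $|\zeta|<L-1$, where $L$ is a large constant.

For a shock, we take the orbit of Lemma~\ref{lem profile} with $\alpha(0)=1/2$, and join it to its end states by a cutoff on $L-2\le|\zeta|\le L-1$. We set $\alpha_\beta=(\bt_\beta^r-\theta_-^r)/[\theta^r]$, and $c_\beta$ is the Rankine--Hugoniot speed.

For the other fronts, $\alpha_\beta$ is a fixed function with $\alpha_\beta'$ supported in $[-1,1]$, and $\bt_\beta=\theta_-+\alpha_\beta[\theta]$. We set $c_\beta=\hl$ for a non-physical front and $c_\beta=-[\theta^r]/[\theta^p]$ for a rarefaction. Since $d\theta^p=-d\theta^r/\lambda_i$ along an $i$-rarefaction curve, the latter speed lies between the characteristic speeds of the end states.

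The \emph{zone} of $\beta$ is $\{|x-x_\beta|\le L\s\}$. We let $\bt(x)=\bt_\beta((x-x_\beta)/\s)$ in this zone, and $\bt$ is constant between zones. With $\alpha_\beta$ evaluated at $(x-x_\beta)/\s$, the weight is
\begin{equation}\label{weight}
a(x)=1+\frac1{\de_*}\Bigl(C_0\mathsf Q+\sum_{\text{1-shocks}}|s_\beta|(1-\alpha_\beta)+\sum_{\text{2-shocks, non-physical}}|s_\beta|\alpha_\beta\Bigr).
\end{equation}
The lattice values $\bt_x$ and $a_x$ are the averages of these functions over $[x,x+1]$.

The constants are chosen in the following order. First come $C_0$ and the constants $K,\hl,\de_1$ of Section~\ref{sec fronts}, which depend only on $V$ and $U_*$. Then we take $\kappa\ll\de_1$, $\de_*\ll\kappa$ and $\de_0\ll\kappa\de_*$, so that $1\le a\le1+\kappa$. Then come $\de$, $M$ and $L$. Finally $N\to\infty$.

\subsection{Stopping times}\label{sec stopping}
We use a Poisson clock of rate $1/\ell$, independent of the chain. The fronts are at rest between rings. At a ring, each front moves by $\ell v_\beta$, where $v_\beta$ is an \emph{admissible speed}. For a $2$-shock this means $v_\beta\in(\de\mathbb Z\cap[0,\hl])\cup\{\hl\}$, and for a $1$-shock $-v_\beta$ belongs to this set. For the other fronts $v_\beta=c_\beta$. With $\hl>1+\sqrt{c_2}$, the gap between adjacent fronts can decrease only if they approach.

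Let $d_m=4(L+2)(10M)^{M-m}\s$. Initially we space the fronts of each Riemann problem at distance $2d_0$. Suppose that $m$ interactions have occurred and that all gaps exceed $d_m$. After the next move they exceed $d_m/2$. If some gap is now at most $d_m$, the leftmost such pair, at positions $x_-<x_+$, interacts. Keeping their order, we place the outgoing $1$-fronts at the points $x_--2jd_{m+1}$ and the other outgoing fronts at the points $x_++2jd_{m+1}$, $j=1,2,\dots$. All gaps then exceed $d_{m+1}$, so the zones remain disjoint.

\emph{An interaction does not increase $a$ at any point.} Indeed, consider the contribution of the fronts involved to the sums in \eqref{weight}. To the left of the incoming zones, the old contribution is the strength of the incoming $1$-shocks, and the new one is at most the strength of the outgoing $1$-shocks. The same holds on the right for $2$-shocks and non-physical fronts. In between, the new contribution is zero. So the sums increase by at most $C|ss'|$. For $C_0$ large, this is compensated by the decrease of $C_0\mathsf Q$.

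We stop the construction at ring number $\lceil2NT/\ell\rceil$. Until then, for large $N$, all zones lie in $|x|\le N(\Lambda_0+3\hl T)$, away from the ends of the chain.

\section{Estimates for the terms localized at one front}\label{sec fronts}
This section is deterministic. We regard $\bt$ and $a$ as functions of $\zeta=(x-x_\beta)/\s\in[-L,L]$. For $W=(w,z)\in H^1(-L,L)$ and $v\in\R$, define
\[
\cR_\beta(W,v)=\int\Bigl\{-a'\bigl(wz+v\eta_{\bt}(W)\bigr)+aW\cdot(\bt''+J\bt')+va\,\bt'\cdot\bigl(\UU(\bt+W)-\UU(\bt)\bigr)\Bigr\}d\zeta .
\]
Let $\cN_\beta=\sup|w|$ for a rarefaction, and $\cN_\beta=\sup|W|^2$ otherwise. Let $\mathsf e_\beta$ be $\de|s_\beta|$ for a shock, $s_\beta^2$ for a rarefaction, and $|s_\beta|$ for a non-physical front. By Lemma~\ref{lem ft}, $\sum_\beta\mathsf e_\beta\le C\de$.

\begin{prop}\label{prop front}
If $L$ is large enough, then for every front $\beta$ and every $W$ there is an admissible speed $v$ such that
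\[
\cR_\beta(W,v)+\frac1\kappa\int a'^2|W|^2+\de_*^2|s_\beta|(v-c_\beta)^2\le(1-3\kappa)\int|W'|^2+C\mathsf e_\beta-c_\de\cN_\beta .
\]
\end{prop}

We drop the index $\beta$ and write $s$ for $|s_\beta|$. In each case below, the term $\cN$ is obtained from
\begin{equation}\label{sup}
|W(\zeta)-W(\zeta')|^2\le2L\int|W'|^2,
\end{equation}
by averaging in $\zeta'$ against $\alpha'$.

\subsection{Rarefactions}
Here $a$ is constant, $(\bt^r)'+c(\bt^p)'=0$, and $c(\bt^r)'=|c|s\alpha'$. Hence
\[
\cR=a\int\Bigl\{-W'\cdot\bt'+|c|s\alpha'\bigl(R(\bt^r+w)-R(\bt^r)-w/c^2\bigr)\Bigr\}.
\]
Since $R''<0$ and $R'(\bt^r)=c^{-2}+O(s)$, the last parenthesis is at most
\[
-C^{-1}\min(w^2,|w|)+Cs|w|\le C's^2-s|w| .
\]
Thus $\cR\le\kappa\int|W'|^2+Cs^2-C^{-1}s^2\int\alpha'|w|$, and \eqref{sup} gives the claim.

\subsection{Non-physical fronts}
We take $\hl$ so large that $wz+\hl\eta_{\bt}(W)\ge|W|^2$. We have $a'=s\alpha'/\de_*$ and $s\ll\kappa\de_*$. Integrating the term with $\bt''$ by parts, we get
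\[
\cR+\frac1\kappa\int a'^2|W|^2\le\kappa\int|W'|^2+Cs+\int s\alpha'\Bigl(-\frac{|W|^2}{2\de_*}+C|W|\Bigr).
\]
Young's inequality and \eqref{sup} give the claim.

\subsection{Shocks}
Write $\av{\cdot}=\int_0^1\cdot\,d\alpha$ and $\mathsf d(u)=\av{\alpha(1-\alpha)u_\alpha^2}$. We use the following inequality.

\begin{lemm}[{\cite[Proposition 3.3]{KV}}]\label{lem KV}
For every $K>0$ and all sufficiently small $\de_1>0$, every $u$ with $\av{u^2}\le K$ and $\mathsf d(u)<\infty$ satisfies
\[
-\frac1{\de_1}\bigl(\av{u^2}+2\av u\bigr)^2+(1+\de_1)\av{u^2}+\frac23\av{u^3}+\de_1\av{|u|^3}\le(1-\de_1)\mathsf d(u).
\]
\end{lemm}

We also use $\av{u^4}\le C\av{u^2}(\av{u^2}+\mathsf d(u))$. This is Ladyzhenskaya's inequality on the unit sphere, for functions of the height $2\alpha-1$.

By the reflection $(\zeta,z,\theta^p,v)\mapsto(-\zeta,-z,-\theta^p,-v)$, it is enough to treat a $2$-shock. We first work with the profile before the cutoff, with $W$ extended to $\R$ by constants. We show that some admissible $v$ satisfies
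\begin{equation}\label{exact}
\cR+\de_*^2s(v-c)^2+\kappa s\av{|W|^2}\le(1-4\kappa)\int|W'|^2+C\de s .
\end{equation}
In this proof, $C$ does not depend on $\de_1$, $\kappa$ or $\de_*$.

Since $\bt''+J\bt'=-c\,G''(\bt)\bt'$, we have $\cR=\cR_0+(v-c)Y$, where
\begin{align*}
\cR_0&=-\frac s{\de_*}\av{wz+c\eta_{\bt}(W)}-cs\bigl\langle a\bigl(R(\bt^r+w)-R(\bt^r)-R'(\bt^r)w\bigr)\bigr\rangle,\\
Y&=-\frac s{\de_*}\av{\eta_{\bt}(W)}+\Bigl\langle a\frac{d\bt}{d\alpha}\cdot\bigl(\UU(\bt+W)-\UU(\bt)\bigr)\Bigr\rangle .
\end{align*}
Decompose $W=\de_*\bigl(u(1,-1/c)+g(1/c,1)\bigr)$ and set $E=\av{u^2+g^2}$. Then
\[
\cR_0\le Cs\de_*E,\qquad Y\le s\de_*\bigl(-E/C+C\sqrt E\bigr),\qquad |Y|\le Cs\de_*(E+\sqrt E).
\]

\noindent\textbf{Case 1: $E\ge K$.} We choose $K\ge1$ so that $Y\le-s\de_*E/C$ in this case. We then choose $\hl$ so large that $v=\hl$ gives $\cR\le-2s\de_*E$. For small $\de_*$ this implies \eqref{exact}.

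\smallskip
\noindent\textbf{Case 2: $E\le K$.} Let $\de_1$ be given by Lemma~\ref{lem KV}. Put
\[
\mathsf B=E+\mathsf d(u)+\mathsf d(g),\qquad \mathsf P=cks\de_*^2/2 .
\]
Ladyzhenskaya's inequality gives $\av{u^4+g^4}\le C\mathsf B$ and $\av{|u|^3+|g|^3}\le C\min(\mathsf B,\sqrt{\mathsf B})$. We have $R'(\bt^r)=c^{-2}+O(s)$ and $R''(\bt^r)=-k+O(s)$, and $R$ is globally Lipschitz. So the following expansions hold for all $W$:
\begin{align*}
wz+c\eta_{\bt}(W)&=\frac c2\Bigl(z+\frac wc\Bigr)^2-\frac{ck}3w^3+O(sw^2+w^4),\\
R(\bt^r+w)-R(\bt^r)-R'(\bt^r)w&=-\frac k2w^2+O(sw^2+|w|^3).
\end{align*}
Here $z+w/c=\de_*(1+c^{-2})g$ and $w=\de_*(u+g/c)$. We apply Young's inequality, with parameter $\de_*$, to the terms of $w^2$ and $w^3$ that contain $g$. Since $|a-1|$, $\de_*$ and $s/\de_*$ are at most $\kappa$, we obtain
\begin{equation}\label{R0}
\frac{\cR_0}{\mathsf P}\le-\frac{\av{g^2}}{C\de_*}+\av{u^2}+\frac23\av{u^3}+C\kappa\mathsf B .
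\end{equation}
In the same way, \eqref{profile} gives
\begin{gather}
\hat Y:=-\frac{c^2Y}{s\de_*}=\av{u^2}+2\av u+O\bigl(\av{g^2}^{1/2}+\kappa\sqrt{\mathsf B}\bigr),\qquad|\hat Y|\le C,\label{Yhat}\\
\int|W'|^2=(1+O(s))\,\mathsf P\,\bigl(\mathsf d(u)+\mathsf d(g)\bigr).\label{diss}
\end{gather}
Take $v=c+2c^3k\de_*\hat Y/\de_1$. For small $\de_*$ this speed lies in $(0,\hl)$, and by \eqref{Yhat},
\[
\frac{(v-c)Y+\de_*^2s(v-c)^2}{\mathsf P}\le-\frac{2\hat Y^2}{\de_1}\le-\frac{(\av{u^2}+2\av u)^2}{\de_1}+\frac C{\de_1}\bigl(\av{g^2}+\kappa^2\mathsf B\bigr).
\]
We add \eqref{R0} and use \eqref{diss} and Lemma~\ref{lem KV}. The left side of \eqref{exact} minus $(1-4\kappa)\int|W'|^2$ is then at most
\[
\mathsf P\Bigl\{-\de_1\bigl(\av{u^2}+\mathsf d(u)\bigr)-\mathsf d(g)-\Bigl(\frac1{C\de_*}-\frac C{\de_1}\Bigr)\av{g^2}+C\Bigl(\kappa+\frac{\kappa^2}{\de_1}\Bigr)\mathsf B\Bigr\}\le0 .
\]
Rounding $v$ to an admissible speed costs at most $C\de s$. This proves \eqref{exact}.

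\smallskip
\noindent\textbf{The cutoff.} By \eqref{profile},
\[
\frac1\kappa\int a'^2|W|^2\le\frac{Cs^3}{\kappa\de_*^2}\av{|W|^2}\le\frac{\kappa s}2\av{|W|^2}.
\]
By \eqref{sup}, $\frac{\kappa s}2\av{|W|^2}+\kappa\int|W'|^2\ge c'\cN/L$. The cutoff changes the coefficients $a'$, $\bt'$ and $\bt''$ only on $|\zeta|\ge L-2$, where they are exponentially small. It therefore changes $\cR+\kappa^{-1}\int a'^2|W|^2$ by at most $C'e^{-c'L}(1+\cN)$. Here $c',C'>0$ depend on the front but not on $L$. Since only finitely many fronts occur, one large $L$ proves Proposition~\ref{prop front}. \qed

\section{Weighted relative entropy with shifts}\label{sec shifts}
In the zone of $\beta$, we regard the linear interpolation of $W_x$ as a function of $\zeta$. At each ring, $v_\beta$ is the smallest admissible speed that satisfies Proposition~\ref{prop front}. We now let $\mu_t$ be the law of $\om(t)$ under $Q$, conditioned on the clock and on all speeds chosen so far. Then $\cH$ is computed from $\mu_t$ and the current $\bt$ and $a$. Since the clock is independent of the chain, Lemma~\ref{lem entropy} applies between rings.

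\subsection{Estimates between and at stopping times}
Let $\cH^+$ be the expected value of the weighted entropy if the clock rings at time $t$, after the conditioning and the move, but before any interaction.

\begin{lemm}\label{lem drift}
For large $N$ and almost every $t$,
\[
\frac{d\cH}{dt}+\frac{\cH^+-\cH}\ell+\de_*^2\,\E\sum_\beta|s_\beta|(v_\beta-c_\beta)^2\le C\de+C\cC .
\]
\end{lemm}

\begin{proof}
We call a term \emph{negligible} if it is bounded by $C_\de\s^{-1/4}(1+\cD+\sum_\beta\E\cN_\beta)$.

Let $\mathbf v=(v_\beta)$, which takes at most $C_\de$ values, and let a superscript $\mathbf v$ denote conditioning on it. Let $\iota_x\ge0$ be the conditional mutual information of $\mathbf v$ and $\om_x$ given $\cF_{x-1}$. With $\bt$ unchanged, the averages of $e_x^{\mathbf v}$ and $k_x^{\mathbf v}$ over $\mathbf v$ are $e_x+\iota_x$ and $k_x+\iota_x$. The chain rule gives $\sum_x\iota_x\le C_\de$. If $Z$ is the union of the zones, then \eqref{loc4} yields
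\begin{equation}\label{small}
\frac1\s\sum_{x\in Z}(\mathsf r_x+k_x+\iota_x)\le C_\de\s^{-1/2}(1+\cD).
\end{equation}

Let $a^+,\bt^+$ be the weight and profile after the move. The sequences $\nabla a$, $\cL\bt$, $(a^+-a)/\ell$ and $(\bt^+-\bt)/\ell$ are supported in $Z$ and bounded by $C_\de/\s$. The first and third vanish in the zones of rarefactions.

We compute $(\cH^+-\cH)/\ell$ in three steps. The conditioning contributes $\ell^{-1}\sum a_x\iota_x$, which is negligible. For the change of weight, we apply \eqref{loc1} to each conditioned law. For the change of profile, we use \eqref{gibbs2} and the bound on $m_x$ in \eqref{loc1}. By \eqref{small} and the Cauchy--Schwarz inequality, $(\cH^+-\cH)/\ell$ equals
\[
\E\sum_x\Bigl\{\frac{a_x^+-a_x}\ell\,\eta_{\bt_x}(W_x)-a_x^+\frac{\bt_x^+-\bt_x}\ell\cdot\bigl(\UU(\bt_x+W_x)-\UU(\bt_x)\bigr)\Bigr\}
\]
up to negligible terms. Similarly, \eqref{entropy}, \eqref{loc4} and Young's inequality bound $d\cH/dt$, up to negligible terms, by
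\[
-(1-2\kappa)\cD+C\cC+\E\sum_x\Bigl\{\frac\s\kappa|\nabla a_x|^2|W_x|^2-\nabla a_x\,w_xz_x+a_xW_x\cdot(\cL\bt)_x\Bigr\}.
\]

In each zone, these two sums together form a Riemann sum for $\cR_\beta(W,v_\beta)+\kappa^{-1}\int a'^2|W|^2$. The error is at most $C_\de(\ell/\s)(1+\sup|W|^2+\int|W'|^2)$. For a rarefaction we need a bound without $\sup|z|$. In that case the integrand grows linearly in $W$ and is linear in $z$. Since the $\bt_x$ are cell averages, the coefficients of $z_x$ add up exactly to $a([\theta^r]+c_\beta[\theta^p])=0$, as they do in the integral. So we may subtract a constant from $z$, and by \eqref{sup} the error is at most $C_\de(\ell/\s)(1+\sup|w|+\int|W'|^2)$.

Finally, \eqref{loc3} gives $\sum_\beta\E\int|W'|^2\le\cD+C_\de\s^{-1/4}$, so these errors are negligible too. By Proposition~\ref{prop front}, the left side in the lemma is at most
\[
-\kappa\cD-c_\de\sum_\beta\E\cN_\beta+C\de+C\cC
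\]
plus negligible terms. The latter are absorbed when $N$ is large.
\end{proof}

An interaction does not increase $a$, and it changes $\bt$ on at most $C_\de\s$ sites. By \eqref{gibbs1}, \eqref{gibbs2} and Young's inequality, it replaces $\cH$ by at most
\begin{equation}\label{interaction}
(1+1/M)\cH+C_\de\s .
\end{equation}

\subsection{Proof of Proposition \ref{prop stab}}
By \eqref{gibbs1} and \eqref{gibbs2}, we have $\cH(0)\le CH(Q_0|P_0)+C\de N+C_\de\s$. Let $m$ be the number of interactions so far, so that $(1+1/M)^{-m}\in[1/3,1]$. Let
\[
\Pi=\ell\sum_{\text{past rings}}\ \sum_\beta|s_\beta|(v_\beta-c_\beta)^2,\qquad \mathcal Z=(1+1/M)^{-m}\cH+\frac{\de_*^2}3\Pi-C_\de\s m .
\]
Condition on the history up to one ring. Let $\mathcal Z(u)$ be the value after a further time $u$ without a ring, and let $\mathcal Z^+(u)$ be the expected value just after a ring at that time. The expected increment of $\mathcal Z$ up to the next ring or time $u_0$, whichever comes first, is
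\[
\int_0^{u_0}e^{-u/\ell}\Bigl(\mathcal Z'(u)+\frac{\mathcal Z^+(u)-\mathcal Z(u)}\ell\Bigr)du .
\]
By Lemma~\ref{lem drift} and \eqref{interaction}, the parenthesis is at most $C\de+C\cC$. We sum over the rings and use \eqref{girsanov}. Let $\mathsf G$ be the event that the construction has not stopped by time $NT$. It depends only on the clock, and its probability tends to $1$. For large $N$ and all $t\le T$,
\begin{equation}\label{global}
\E\bigl[(\cH+\Pi)(Nt)\,\mathbf 1_{\mathsf G}\bigr]\le CN\mathsf k_\de,\qquad \mathsf k_\de=\mathsf k+\de(1+T).
\end{equation}

Let $\psi(j\ell/N)$ be the step function of $y=x/N$ formed by the fronts after ring $j$. Between these times, let the fronts of $\psi$ move linearly with the speeds $v_\beta$. Each interaction then makes $\psi$ jump by at most $C_\de\e$ in $L^1$. Let $t'$ be $\ell/N$ times the number of rings up to time $Nt$, so that $\E|t'-t|\le(\ell T/N)^{1/2}$. By \eqref{loc2} and \eqref{global},
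\begin{equation}\label{first}
\E\bigl[\|U^N(t)-\psi(t')\|_{L^1(\Omega)}\mathbf 1_{\mathsf G}\bigr]\le C\sqrt{\Lambda\mathsf k_\de}+o(1).
\end{equation}

The semigroup is $L^1$-Lipschitz in time and in the data. On step functions it agrees, for a short time, with the juxtaposed Riemann solutions \cite[Chapter 8]{Bre}. For a Lipschitz path $\psi$ in its domain, \cite[Theorem 2.9]{Bre} states that
\[
\|\psi(t')-\mathcal S_{t'}\psi(0)\|_{L^1}\le C\int_0^{t'}\liminf_{\vartheta\downarrow0}\frac{\|\psi(u+\vartheta)-\mathcal S_\vartheta\psi(u)\|_{L^1}}{\vartheta}\,du .
\]
In our case the integrand is at most $C\sum_\beta(|s_\beta||v_\beta-c_\beta|+\mathsf e_\beta)$, and the jumps add $C_\de\e$. On $\mathsf G$ we have $t'\le2T$, so the Cauchy--Schwarz inequality gives
\[
\|\psi(t')-\mathcal S_tU^0\|_{L^1}\le C\sqrt{T\Pi/N}+C\de(1+T)+C|t'-t|+C_\de\e .
\]
We combine this with \eqref{global} and \eqref{first}, using $T\le\Lambda$ and the independence of $\mathsf G$ from the chain. Letting $N\to\infty$ and then $\de\to0$ completes the proof. \qed

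\section{Proof of Proposition \ref{prop upper}}\label{sec upper}
We take $\bt\equiv\theta_*$. By \eqref{gibbs2}, $H(Q_0|\pi)\le CN$. Lemma~\ref{lem entropy} with $a\equiv1$ and $\kappa=1/2$, together with \eqref{girsanov}, gives
\[
\int_0^{NT}(\cD+\cC)\,dt\le CN,\qquad\text{and hence}\qquad \int_0^{NT}\sum_x\mathsf r_x\,dt=o(N^2).
\]
By Lemma~\ref{lem local}, the fields $W_x$, $\xi_x^x$ and $\xi_{x+1}^x$, in macroscopic variables, converge in mean square on $\Omega_T$ to $\theta(U)-\theta_*$. By \eqref{loc1}, $e_x$ converges in $L^1(\Omega_T)$ to $\eta(U|U_*)$.

We test the equation $\frac d{dt}\E\om_x=(\cL\,\E b)_x-\E(h_x-h_{x-1})$ against a smooth macroscopic function. The viscous term is $O(\e)$ and the term with $h$ is $O(\sqrt\e)$. So $U$ is a weak solution, and the profile $\E\om_x(0)$ converges weakly to $U(0)$. Since $P_0$ is a product measure, we have $H(Q_0|P_0)\ge\sum_x\eta(\E\om_x(0)|\UU(\theta_x^0))$. By convexity,
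\begin{equation}\label{initial}
\liminf N^{-1}H(Q_0|P_0)\ge\int_\Omega\eta(U(0)|U^0)\,dy .
\end{equation}

Now let $a_x(t)=\phi(t/N,x/N)$, with $\phi$ as in \eqref{rate}. We apply \eqref{entropy} with $\kappa=1$, add the term $\sum_x\dot a_xe_x$, and integrate in time. We have $\int\mathcal X\,dt\le C\s$, so the term containing $\mathcal X$ contributes $O(\sqrt{\s N})=o(N)$. Since $\cH$ vanishes at both ends of the time interval,
\[
\liminf\frac1N\int_0^{NT}\cC\,dt\ge\iint_{\Omega_T}\Bigl(-\phi_t\,\eta(U|U_*)+\phi_y\,(\tau(r)-\theta_*^r)(p-\theta_*^p)\Bigr).
\]
Because $U$ is a weak solution, the right side is $\langle\eta(U)_t+q(U)_y,\phi\rangle$. We add \eqref{initial}, use \eqref{girsanov}, and take the supremum over $\phi$. \qed

\section{Proof of Proposition \ref{prop lower}}\label{sec lower}
Extend $U$ by $U_*$ outside $\Omega$. By the equation, $U$ is Lipschitz in time with values in $L^1$, and it is BV in $(t,y)$. As $\lambda\uparrow1$, the weak solutions $U(\lambda t+(1-\lambda)T/2,\lambda y)$ converge to $U$ in $L^2$, and the upper limit of their rates is at most $I(U)$. So we may assume that $U$ is such a solution on an open time interval containing $[0,T]$.

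\subsection{Insertion of viscous profiles}\label{sec recovery}
Let $\Phi$ be the Lipschitz potential with $\Phi_y=U$ and $\Phi_t=J\theta(U)$. Given another potential $\Phi^\e$, define
\[
\bar U=\Phi_y^\e,\qquad \mathsf h=\Phi^\e_t-J\theta(\bar U)-\e\,\theta(\bar U)_y .
\]

\begin{lemm}\label{lem recovery}
For each $\de>0$ there are potentials $\Phi^\e$ with the following properties. Near $\partial\Omega$ we have $\bar U=U_*$ and $\mathsf h=0$. We have $\bar U(t)\to U(t)$ in $L^2$, uniformly on $[0,T]$, and
\[
\limsup_{\e\to0}\frac1{4\e}\iint_{\Omega_T}|\mathsf h|^2\le\int_{J_U\cap\Omega_T}\mathsf p^+dt+C\de ,
\]
with $C$ independent of $\de$. Moreover, uniformly in $t$ and $\e$, the functions $\bar U$, $\e\bar U_t$, $\e\bar U_y$, $\e^2\bar U_{yy}$ are bounded in $L^\infty$, and $\bar U_t$, $\bar U_y$, $\e\bar U_{yy}$ are bounded in $L^1(dy)$.
\end{lemm}

\begin{proof}
Fix a mollifier $\varrho$ supported in the unit disk.

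\smallskip
\noindent\textbf{Step 1: one straight jump.} Let $\mathsf j=(U_-,U_+,c)$ satisfy the Rankine--Hugoniot relation. Let $U_{\mathsf j}(\zeta)$, with $\zeta=y-ct$, be the mollification of this jump by $\varrho$. For $\Psi\in C_c^\infty(\R;\R^2)$, put
\[
\tilde\theta=\theta(U_{\mathsf j}+\Psi'),\qquad \mathcal E(\mathsf j,\Psi)=\frac14\int|\tilde\theta'+\cP'(\tilde\theta)|^2d\zeta .
\]
We claim that $\inf_\Psi\mathcal E(\mathsf j,\Psi)\le\mathsf p^+$. If $\mathsf p<0$, the orbit of Lemma~\ref{lem profile} goes from $\theta_-$ to $\theta_+$, and the integrand vanishes on it. If $\mathsf p>0$, the reversed orbit satisfies $\tilde\theta'=\cP'(\tilde\theta)$, and its cost is $\int\cP'(\tilde\theta)\cdot\tilde\theta'=\mathsf p$. Cutting off the tails changes the cost by an arbitrarily small amount.

The profile is of the form $U_{\mathsf j}+\Psi'$ once its difference from $U_{\mathsf j}$ has integral zero. We achieve this by adding, where the profile is constant, a bump of length $L'$ and height $O(1/L')$. This costs $O(1/L')$, which proves the claim.

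\smallskip
\noindent\textbf{Step 2: the potential.} We use the structure theorem for BV functions \cite[Chapter 3]{AFP}. By the Rankine--Hugoniot relation, $J_U$ is covered, up to a null set, by countably many $C^1$ graphs $y=\gamma(t)$. On these graphs, $\dot\gamma=c$ at almost every point of $J_U$. The infimum in Step 1 may be taken over a fixed countable set of $\Psi$. By inner regularity, there are finitely many disjoint compact sets $K_i\subset J_U\cap\Omega_T$, graphs $\gamma_i$ containing them, and functions $\Psi_i$, such that
\[
|DU|\Bigl(J_U\cap\Omega_T\setminus\bigcup_iK_i\Bigr)\le\de,\qquad \mathcal E(\mathsf j,\Psi_i)\le\mathsf p^++\de|[U]|\quad\text{on }K_i .
\]
Let $K_i'$ be the projection of $K_i$ on the time axis. Take open neighborhoods $O_i$ of $K_i'$ so small that the pieces of the $\gamma_i$ over their closures are disjoint and lie in $\Omega_T$. Let $\chi_i\in C_c^\infty(O_i;[0,1])$ be equal to $1$ near $K_i'$, and define
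\[
\Phi^\e=\Phi*\varrho_\e+\e\sum_i\chi_i(t)\,\Psi_i\Bigl(\frac{y-\gamma_i(t)}\e\Bigr).
\]
The convergence of $\bar U$ and the bounds on its derivatives follow from $U\in L^\infty_tBV_y$.

\smallskip
\noindent\textbf{Step 3: the cost in the zones.} Choose $L>1+\max_i\sup|\dot\gamma_i|$ such that all $\Psi_i$ are supported in $[-L,L]$. For small $\e$, the zones $\{t\in O_i,\ |y-\gamma_i(t)|\le L\e\}$ are disjoint. In them, $\mathsf h$ is bounded by a constant that does not depend on the $O_i$. So the part over $O_i\setminus K_i'$ costs at most a constant times $|O_i\setminus K_i'|$. We choose the $O_i$ so that these contributions add up to less than $\de$.

At almost every point of $K_i$, the blow-ups of $U$ converge in $L^1_{\rm loc}$ to the jump $\mathsf j$. The potential of this jump satisfies $\Phi_t=-c(\Phi_y-U_-)+J\theta_-$. This relation is preserved by the mollification and by the corrector. Therefore
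\[
\mathsf h(t,\gamma_i(t)+\e\zeta)\to-\tilde\theta'(\zeta)-\cP'(\tilde\theta(\zeta)).
\]
By dominated convergence, the limiting cost over $K_i'$ is at most $\int_{K_i}\mathcal E(\mathsf j,\Psi_i)\,dt$.

\smallskip
\noindent\textbf{Step 4: the cost outside the zones.} Let $o_\e(X)$ be the mean oscillation of $U$ on the disk $B_\e(X)$, $X=(t,y)$. On the complement $A$ of the zones in $\Omega_T$,
\[
\mathsf h=J\bigl(\theta(U)*\varrho_\e-\theta(U*\varrho_\e)\bigr)-\e\,\theta(U*\varrho_\e)_y,\qquad\text{so that}\qquad|\mathsf h|\le Co_\e .
\]
Poincar\'e's inequality gives $o_\e(X)\le C\e^{-1}|DU|(B_\e(X))$. Also $o_\e(X)\le Co_{2\e}(X')$ when $|X-X'|<\e$. For small $\e$, no point of the $K_i$ is within distance $\e$ of $A$. By Fubini's theorem,
\[
\frac1\e\int_A|\mathsf h|^2\le C\int_{([-\e,T+\e]\times\R)\setminus\bigcup K_i}o_{2\e}\,d|DU| .
\]
Outside $J_U$, we have $o_{2\e}\to0$ at $|DU|$-almost every point. Moreover $|DU|$ gives no mass to the lines $t=0$ and $t=T$. So the upper limit is at most $C\de$.
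\end{proof}

\subsection{The microscopic correction}
Let $\nu$ be the product of the $\nu_{\bt_x}$, for an arbitrary sequence $\bt$. Write $\beta_x=V'(r_x)-\bt_x^r$ for $|x|\le n$ and $\beta_x=0$ otherwise, and set
\[
\Upsilon_x=r_x-R(\bt_x^r)-R'(\bt_x^r)\,\beta_x .
\]
The next lemma is a static form of the second order Boltzmann--Gibbs principle; compare \cite{GJ}.

\begin{lemm}\label{lem BG}
Let $x/N$ lie in a fixed compact subset of $\Omega$. For $\phi\in C_c^\infty$, put $\phi_i=\partial\phi/\partial r_i$, and $\phi_i=0$ for $|i|>n$. Then
\[
\bigl(\E_\nu[\phi\Upsilon_x]\bigr)^2\le C\,\mathsf D(\phi)\log N,\qquad \mathsf D(\phi)=\sum_i\E_\nu(\phi_{i+1}-\phi_i)^2 .
\]
\end{lemm}

\begin{proof}
The function $\Upsilon_x$ has mean zero and bounded variance. By the one-site Poincar\'e inequality and the Riesz theorem, there is $\Gamma_1(r_x)$, with $L^2$ norm at most $C$, such that $\E_\nu[f\Upsilon_x]=\E_\nu[f'\Gamma_1]$ for all $f(r_x)$. Taking $f=r_x$ gives $\E_\nu\Gamma_1=R'-R'=0$. So in the same way $\E_\nu[f\Gamma_1]=\E_\nu[f'\Gamma_2]$, for some $\Gamma_2(r_x)$ with $L^2$ norm at most $C$. Writing $\approx$ for equality up to $O(\mathsf D(\phi)^{1/2})$, we get
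\begin{align*}
\E_\nu[\phi\Upsilon_x]=\E_\nu[\phi_x\Gamma_1]&\approx\E_\nu[\phi_{x+1}\Gamma_1]=\E_\nu[\phi\beta_{x+1}\Gamma_1]=\E_\nu[\phi_x\beta_{x+1}\Gamma_2]\\
&\approx\E_\nu[\phi_{x-1}\beta_{x+1}\Gamma_2]=F(x-1,x+1).
\end{align*}
Here, for $-n-1\le i<x<j\le n+1$,
\[
F(i,j)=\E_\nu[\phi\beta_i\beta_j\Gamma_2]=\E_\nu[\phi_i\beta_j\Gamma_2]=\E_\nu[\phi_j\beta_i\Gamma_2].
\]
The functions $\beta_j\Gamma_2$, $j\ne x$, are orthogonal and have bounded norms. By Bessel's inequality,
\[
\sum_j|F(i+1,j)-F(i,j)|^2\le C\,\E_\nu(\phi_{i+1}-\phi_i)^2,
\]
and the same holds with the roles of $i$ and $j$ exchanged. So the discrete Dirichlet energy of $F$ on this rectangle is at most $C\mathsf D(\phi)$. The function $F$ vanishes on the two sides opposite to the corner $(x-1,x+1)$. The sides have length of order $N$, so the effective resistance between this corner and those two sides is at most $C\log N$ \cite[Chapter 2]{LP}. This proves the lemma.
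\end{proof}

\subsection{The controlled chain}
Let $\bar U_x(t)$ be the average of $\bar U(t/N,\cdot)$ over $[x/N,(x+1)/N]$. Let $\bt_x=\theta(\bar U_x)$, and let $\nu_t$ be the corresponding product measure. Define
\[
\bar h_x=\s\nabla\bt_x+(\bt_x^p,\bt_{x+1}^r)-\Phi_t^\e\Bigl(\frac tN,\frac{x+1}N\Bigr),
\]
so that $\frac d{dt}\bar U_x=(\cL\bt)_x-(\bar h_x-\bar h_{x-1})$ exactly. By the derivative bounds in Lemma~\ref{lem recovery}, the function $\bar h_{\lfloor Ny\rfloor}(Nt)+\mathsf h(t,y)$ is $O(1/\s)$ in $L^\infty$ and $O(1/N)$ in $L^1$. Its squared $L^2$ norm is therefore $O(\e/\s^2)$, and
\begin{equation}\label{macrocost}
\limsup\frac1{4\s N}\int_0^{NT}\sum_x|\bar h_x|^2dt\le\int_{J_U\cap\Omega_T}\mathsf p^+dt+C\de .
\end{equation}

Let $\mathcal G$ be the generator of \eqref{sde} with the added drift $-(\bar h_x-\bar h_{x-1})$. For $\phi\in C_c^\infty$, integration by parts gives
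\[
\E_{\nu_t}\mathcal G\phi=\sum_x\E_{\nu_t}\Bigl[\phi\,\frac{d\bar U_x}{dt}\cdot(b_x-\bt_x)\Bigr],\qquad \frac d{dt}\E_{\nu_t}\phi=\sum_x\E_{\nu_t}\Bigl[\phi\,\frac{d\bt_x}{dt}\cdot(\om_x-\bar U_x)\Bigr].
\]
The second expression minus the first is $\sum_x\frac{d\bt_x^r}{dt}\E_{\nu_t}[\phi\Upsilon_x]$. By Lemma~\ref{lem recovery}, $\sum_x|d\bt_x/dt|\le C_\de$. So by Lemma~\ref{lem BG}, this difference is at most $C_\de(\mathsf D(\phi)\log N)^{1/2}$. The Riesz theorem in $L^2(dt\,\nu_t)$ then gives a field $\tilde h_i(t,\om)$ such that the difference equals $\sum_i\E_{\nu_t}[\tilde h_i\cdot(\partial_{i+1}\phi-\partial_i\phi)]$, and
\begin{equation}\label{microcost}
\frac1{4\s N}\int_0^{NT}\sum_i\E_{\nu_t}|\tilde h_i|^2dt\le\frac{C_\de\log N}{\s}\to0 .
\end{equation}
Thus $\nu_t$ solves the forward equation of \eqref{sde} with the added drift $-(h_x-h_{x-1})$, where $h=\bar h+\tilde h$.

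We now use the following fact. If a weakly continuous flow of laws solves this forward equation with $h$ of finite energy, then it is the flow of time marginals of a path law $Q$ with
\[
H(Q|P)\le H(\nu_0|P_0)+\frac1{4\s}\int_0^{NT}\sum_i\E_{\nu_t}|h_i|^2dt .
\]
See \cite{CL}; it also follows from the superposition principle \cite[Theorem 2.5]{Tre} and Girsanov's theorem.

We have $N^{-1}H(\nu_0|P_0)\to\int_\Omega\eta(U(0)|U^0)\,dy$. With \eqref{macrocost} and \eqref{microcost}, this gives
\[
\limsup N^{-1}H(Q|P)\le I(U)+C\de .
\]
Since the marginals of $Q$ are the $\nu_t$, \eqref{loc2} gives $\E_Q\|U^N-U\|^2_{L^2(\Omega_T)}\to0$. Taking $\de$ small completes the proof. \qed

\appendix
\section{Proof of Lemma \ref{lem ft}}\label{app}
Consider an interaction and put $\mathsf q=2^{k+k'}|ss'|$. New fronts have order at most $k+k'+1$. A continuing front has the least order among the incoming fronts of its family. Hence, for each family and each type of wave, the contribution to $\mathsf V$ increases by at most $C\mathsf q$. The outgoing fronts do not approach one another, so
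\[
\Delta\mathsf V\le C\mathsf q,\qquad \Delta\mathsf Q\le-\mathsf q+C\mathsf q\mathsf V .
\]
For small $\de_0$, induction shows that $\Delta\mathsf Q\le-\mathsf q/2$ and that $\mathsf V+2C\mathsf Q$ does not increase. This proves the first two claims. The non-physical fronts have total strength at most $2^{-k_0}\mathsf V\le\de$.

A rarefaction front is created with strength at most $\de$. If it meets a shock of its own family, the outgoing front of that family is a shock or a weaker rarefaction. If it crosses a front of another family with strength $s'$, its strength is multiplied by at most $1+C|s'|$. Let $\mathsf V'$ be the total strength of the fronts of other families that approach it. For a suitable $C$, the quantity $\mathsf V'+C\mathsf Q$ never increases, and it drops by at least $|s'|$ at each such crossing. So the total factor is at most $e^{C\de_0}\le2$.

Finally, the order attached to a label never changes. Two labels interact at most once: either one of them disappears, or they end up in increasing order of family and no longer approach. A label of order $k+1$ is created only by two labels of order at most $k$, and each interaction creates at most $1+C/\de$ labels. If $n_k$ counts the labels of order at most $k$, then $n_{k+1}\le n_k+(1+C/\de)n_k^2$. All orders are at most $k_0+1$. This bounds the number of labels, and hence the number of interactions. \qed

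\end{document}
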